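\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{Step #1}}.}

\title{\textbf{Essential self-adjointness for infinitely many\\ interacting particles}}
\author{Claude}
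\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Hilbert space of an equilibrium state, the Hamiltonian of an infinitely extended quantum gas is defined by its commutators with local observables. We prove that this operator is essentially self-adjoint. The result holds for bosons and fermions in $\R^d$ with any smooth, rapidly decreasing, superstable pair potential, and for every periodic limit Gibbs state, at any chemical potential and any temperature including zero. There is no ultraviolet cutoff and no smallness assumption. It follows from the proof that the time evolution exists in the thermodynamic limit as a group of automorphisms, that the Green's functions converge, that the limit states are KMS states or ground states, and that disturbances stay within an almost linear light cone.
\end{abstract}

\section{Introduction}

Let $v\in\mathcal S(\R^d)$ be real and even, let $\mu\in\R$, and consider bosons or fermions in $\R^d$ with Hamiltonian
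\begin{equation}\label{H}
 H=\int a^*(x)(-\Delta-\mu)a(x)\,dx+\frac12\iint v(x-y)\,a^*(x)a^*(y)a(y)a(x)\,dx\,dy .
\end{equation}
For a finite number of particles, essential self-adjointness of \eqref{H} is well understood. If $d\le3$, it is enough that $v$ is locally square integrable and that the operator is bounded below. Griesemer and Ku{\ss}maul \cite{GK} derive this from an abstract form of the method of Wienholtz and Simader \cite{Wien,Sim}. A gas of positive density, however, is not described by a vector in Fock space. What survives of \eqref{H} is the commutator $\delta(A)=[H,A]$ with local observables, for example
\[
 \delta(a(f))=-a((-\Delta-\mu)f)-\iint \overline{f(y)}\,v(x-y)\,a^*(x)a(x)a(y)\,dx\,dy .
\]
If $\Omega$ is the cyclic vector of an equilibrium state, then
\begin{equation}\label{L0}
 L_0A\Omega=\delta(A)\Omega
\end{equation}
defines a symmetric operator, which is non-negative at zero temperature. Its essential self-adjointness is the question of existence and uniqueness of the time evolution of the gas. This question has been open since the early work on quantum gases; see \cite[Section 6.3]{BR}. We answer it here.

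To state the result, let $\Al$ be the union, over bounded open sets $O\subset\R^d$, of the algebras of bounded operators in the Fock space over $L^2(O)$. Let $\Al_0\subset\Al$ be the algebra of polynomials in $a(f),a^*(f)$ in the case of fermions, and the span of the Weyl operators $W(f)=e^{i(a(f)+a^*(f))}$ in the case of bosons, where $f\in C_0^\infty(\R^d)$. Our only further assumption on $v$ is \emph{superstability}: there are $b_1>0$ and $b_2\ge0$ such that for all finite configurations
\begin{equation}\label{superstable}
 \sum_{i<j}v(x_i-x_j)\ge\sum_{l\in\Z^d}\big(b_1\NN_l^2-b_2\NN_l\big),
\end{equation}
where $\NN_l$ is the number of points in $l+[0,1)^d$. This holds, for instance, if $v=v_1+v_2$ with $v_1\ge0$, $v_1(0)>0$ and $\hat v_2\ge0$ \cite{Rue70}.

Let $H_n$ be the operator \eqref{H} on the torus $\Lambda_n=(\R/n\Z)^d$, with the potential $v_n=\sum_{q\in\Z^d}v(\cdot+nq)$, and let $\tau^n_t(A)=e^{itH_n}Ae^{-itH_n}$. Fix $0<\beta\le\infty$ and let $\omega_n$ be the Gibbs state of $H_n$ at inverse temperature $\beta$. For $\beta=\infty$ this is the normalized projection onto the ground states.

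\begin{theorem}\label{main}
Every subsequence of $(\omega_n)$ has a further subsequence that converges pointwise on $\Al$. Let $\omega$ be its limit, let $(\HH,\pi,\Omega)$ be the GNS representation of $\omega$, and let $\MM=\pi(\Al)''$. We write $A$ for $\pi(A)$.
\begin{itemize}
\item[(i)] The operator $L_0$ is essentially self-adjoint on $\Al_0\Omega$.
\item[(ii)] Let $L$ be its closure. Then $\tau_t(A)=e^{itL}Ae^{-itL}$ is a group of automorphisms of $\MM$. If $\beta<\infty$, then $\omega$ is a $(\tau,\beta)$-KMS state. If $\beta=\infty$, then $L\ge0$.
\item[(iii)] For $A_1,\dots,A_r\in\Al_0$ and $t_1,\dots,t_r\in\R$, along the subsequence,
\[
 \omega_n\big(\tau^n_{t_1}(A_1)\cdots\tau^n_{t_r}(A_r)\big)\to\sprod{\Omega}{\tau_{t_1}(A_1)\cdots\tau_{t_r}(A_r)\Omega}.
\]
\item[(iv)] Let $A,B\in\Al_0$, with $A$ even in the case of fermions, and let $B_x$ be the translate of $B$ by $x\in\Z^d\setminus\{0\}$. For all $\eps\in(0,1)$ and $s>0$ there is a constant $C$ such that
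\[
 \|[\tau_t(A),B_x]\Omega\|\le C|x|^{-s}\qquad(|t|\le|x|^{1-\eps}).
\]
\end{itemize}
\end{theorem}

The state $\omega$ is translation invariant. If $\beta<\infty$ or $\mu>0$, then (ii) shows that it is not the vacuum, so it has positive density. We assume neither uniqueness of $\omega$ nor a spectral gap, so phase transitions and condensation are not excluded. On the other hand, the smoothness and the decay of $v$ are used. Coulomb potentials and hard cores are not covered, and nothing is claimed about states that are not normal with respect to $\omega$.

As in the Wienholtz--Simader method, the proof consists of a local regularity statement and a localization argument. Local regularity comes from semi-boundedness. Removing a particle cannot lower the energy of a ground state. If $M$ is a weighted local particle number, this fact and \eqref{superstable} give an inequality of the form
\[
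 \|M\phi\|^2\le C\Rea\sprod{(M-1)\phi}{L\phi}+C\sprod{\phi}{M\phi},
\]
and a similar argument controls the momenta. At positive temperature $L$ is not bounded below, but its negative spectrum is exponentially suppressed, and this is enough. We obtain bounds on all moments of the local particle number and momentum. They are uniform in the volume, and they hold for locally perturbed equilibrium states at all times.

For the localization we have no cutoff operators with small double commutators, as in \cite{GK}. Instead we use a local cosine basis to write the gas as a lattice system, and we cut off each lattice site at a level $E$. The truncated system obeys a Lieb--Robinson bound with a velocity that is polynomial in $E$. By local regularity, the error made per site is smaller than any power of $1/E$. It therefore remains small when summed over the light cone.

For classical gases, the equilibrium dynamics was constructed by Lanford \cite{Lan} and by Marchioro, Pellegrinotti and Presutti \cite{MPP}. They also use stationarity to discard configurations with large velocities or densities. For quantum gases, limits of Green's functions were studied in \cite{Rue71,DS,Park}. They yield a unitary group in a Hilbert space that may be larger than $\HH$ \cite[Section 6.3]{BR}; by (ii) and (iii), it is not larger. An infinite-volume dynamics is known for fermions whose interaction has an ultraviolet regularization \cite{NT,GNRS,HLS}, and for continuum models written in a localized frame \cite{BDN}. Buchholz \cite{Buc} and Siebert \cite{Sie} obtain automorphisms of enlarged algebras defined in Fock space. The idea of combining a truncation with a Lieb--Robinson bound is taken from the theory of lattice bosons \cite{KS,DLL}. The closest earlier result is that of Deuchert, Lampart and Lemm \cite{DLL} on the dynamics and the KMS states of the Bose--Hubbard model. We are not aware of an earlier proof of (i) or (ii) for a non-zero smooth pair potential in the continuum at positive density.

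Section \ref{sec:abstract} proves a theorem on lattice systems with unbounded interactions, in which local regularity is a hypothesis. Section \ref{sec:gas} verifies its hypotheses for the gas. Three auxiliary lemmas are collected in the appendix.

\section{The abstract argument}\label{sec:abstract}

For each $l\in\Z^d$ let $\hh_l$ be a Hilbert space with an orthonormal basis $(e_{l,j})_{j\in\N^d}$, where $\N=\{1,2,\dots\}$. For finite $Z\subset\Z^d$ let $\FF_Z$ be the Bose or Fermi Fock space over $\bigoplus_{l\in Z}\hh_l$. Operators in $\FF_Z$ are called \emph{localized} in $Z$. They act in the Fock spaces of larger sets in the usual way, and $\Al$ denotes the algebra of all bounded localized operators. An even operator commutes with every operator localized in a disjoint set. For bosons, all operators count as even. With $a_{l,j}=a(e_{l,j})$ we set
\[
 K_l=\sum_{j}|j|\,a^*_{l,j}a_{l,j},\qquad K_Z=1+\sum_{l\in Z}K_l .
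\]
These operators commute, and $K_Z$ has compact resolvent in $\FF_Z$. We call an operator $A$ localized in $Z$ \emph{tempered} if $A$ and $A^*$ map $C^\infty(K_Z)=\bigcap_mD(K_Z^m)$ continuously into itself. The bounded tempered operators form a $*$-algebra $\Al^\infty$, which is weakly dense in each local algebra. In any locally normal representation we use the norms
\[
 \|\psi\|_m=\sup_l\|(1+K_l)^m\psi\| .
\]
Throughout, $m'$ denotes an integer that depends on $m$ and on fixed data. Neither $m'$ nor the constants $C$ depend on the volume, and both may change from line to line. By H\"older's inequality, a tempered operator satisfies $\|A\psi\|_m\le C\|\psi\|_{m'}$.

Let $Q_R=\{l\in\Z^d:|l|_\infty\le R\}$. We identify $\T_n=(\Z/n\Z)^d$, $n\ge10$, with a cube centered at the origin, and measure distances in $\T_n$ periodically. We consider self-adjoint operators $H_n$ in $\FF_{\T_n}$ with the following properties.
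\begin{itemize}
\item[(a)] The operators $e^{-tH_n}$, $t>0$, are of trace class and $C^\infty(H_n)=C^\infty(K_{\T_n})$. On this space $H_n=\sum_Z\Phi^n_Z$, where $Z\subset\T_n$ has at most four points, $\Phi_Z^n$ is even, symmetric and localized in $Z$, and for all $m$
\begin{equation}\label{tempered}
 \|K_Z^m\Phi^n_ZK_Z^{-m'}\|\le C_m(1+\diam Z)^{-m}.
\end{equation}
\item[(b)] There are operators $\Phi_Z$, $Z\subset\Z^d$, of the same kind and obeying \eqref{tempered}, such that
\[
 \|K_Z^m(\Phi^n_Z-\Phi_Z)K_Z^{-m'}\|\le C_mn^{-m}\qquad(Z\subset Q_{n/5}).
\]
\end{itemize}
Let $\Omega_n$ be the square root of the density matrix of the Gibbs state $\omega_n$. We regard it as a vector in the space of Hilbert--Schmidt operators, on which operators in $\FF_{\T_n}$ act by left multiplication. Let $L_n\psi=H_n\psi-\psi H_n$. Then $L_n\Omega_n=0$ and $e^{itL_n}Xe^{-itL_n}=\tau_t^n(X)$. For all vectors $\psi$ that occur below, $H_n^j\psi H_n^k$ is Hilbert--Schmidt for all $j,k$, which justifies the algebraic manipulations. The last hypothesis is local regularity.
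\begin{itemize}
\item[(c)] Let $X$ be bounded with bounded commutators $\ad_{H_n}^kX$ of all orders, and let $[X]_m=\sum_{k\le m}\|\ad^k_{H_n}X\|$. Then for all $m$
\[
 \|X\Omega_n\|_m\le C_m[X]_{m'} .
\]
\end{itemize}

For tempered $A$ we define $\delta(A)=\sum_Z[\Phi_Z,A]$ and $\delta_n(A)=\sum_Z[\Phi^n_Z,A]=[H_n,A]$. Suppose $A$ is localized in $Y$. In the expansion of $\delta^k(A)$ into multiple commutators, the $i$th set $Z_i$ must meet $Y\cup Z_1\cup\dots\cup Z_{i-1}$. Moreover, $\sum_{Z\ni l}(1+\diam Z)^{-m}<\infty$ for $m>3d$. By \eqref{tempered}, the expansion therefore converges absolutely. More precisely, for given $k,m$ there is an $m_1$ such that, for every $m_2$,
\begin{equation}\label{deltak}
 \|A\psi\|_{m_1}\le c\|\psi\|_{m_2}\ \text{ for all }\psi\quad\Longrightarrow\quad\|\delta^k(A)\psi\|_m\le Cc\,|Y|^k\|\psi\|_{m_3},
\end{equation}
where $C$ and $m_3$ depend only on $k,m,m_2$. The same holds for $\delta_n$, uniformly in $n$.

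\begin{theorem}\label{abstract}
Assume (a)--(c). Then the conclusions of Theorem \ref{main} hold with $\Al^\infty$ in place of $\Al_0$.
\end{theorem}

\noindent\emph{Remarks.}
\begin{enumerate}
\item Hypothesis (c) is the main assumption. It is the counterpart of the local regularity hypothesis in \cite{GK}. For $\beta=\infty$ it says that vectors of bounded excitation energy have bounded local moments.
\item Translation invariance of the interaction is not assumed. The translate $B_x$ is defined by shifting the labels $l$.
\end{enumerate}

The approximating dynamics is defined as follows. For $E\ge1$ let $P_l=1(K_l\le E)$ and $P_Z=\prod_{l\in Z}P_l$. Put $\tilde\Phi_Z=P_Z\Phi_ZP_Z$ if $\diam Z\le E$, and $\tilde\Phi_Z=0$ otherwise. By \eqref{tempered} there is a $c_0>0$ such that
\begin{equation}\label{J}
 \sup_l\sum_{Z\ni l}\|\tilde\Phi_Z\|\le CE^{c_0}.
\end{equation}
We fix $\eps\in(0,1)$, choose $E=R^\eta$ with $\eta=\eps/(2c_0+2)$, and set
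\[
 \tilde H=\sum_{Z\subset Q_R}\tilde\Phi_Z,\qquad A_R(t)=e^{it\tilde H}Ae^{-it\tilde H}.
\]
The operator $\tilde H$ is bounded and does not depend on $n$. It commutes with $(1+K_l)^m(1-P_l)$ for all $l$, so that
\begin{equation}\label{U}
 \|e^{it\tilde H}\psi\|_m\le(1+E)^m\|\psi\|+\|\psi\|_m .
\end{equation}
If $A\in\Al^\infty$ and $R$ is large, then $A_R(t)$ belongs to $\Al^\infty$ and is localized in $Q_R$.

\begin{proof}[Proof of Theorem \ref{abstract}]
We use Lemmas \ref{regular} and \ref{local} below.

\step{1} The limit state.

By (c) with $X=1$, $\sup_n\|\Omega_n\|_m<\infty$. Since $K_Z$ has compact resolvent, the density matrices of the states $\omega_n$ on $\FF_Z$ form a precompact set in trace norm. This gives convergent subsequences, and from now on $n$ runs through one of them. The limit $\omega$ is locally normal and $\|\Omega\|_m<\infty$ for all $m$. Inserting the projections $1(K_Z\le E)$ shows that $\omega_n(A)\to\omega(A)$ for every tempered $A$. The series for $\delta_n$ converges uniformly in $n$, so (b) gives
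\begin{equation}\label{limit}
 \|(A+\delta_n(B))\Omega_n\|\to\|(A+\delta(B))\Omega\|,\qquad\omega_n(A\delta_n(B))\to\omega(A\delta(B))
\end{equation}
for $A,B\in\Al^\infty$. Since $L_n$ is symmetric, it follows that $\sprod{A\Omega}{\delta(B)\Omega}=\sprod{\delta(A)\Omega}{B\Omega}$. Hence $L_0$ is well defined and symmetric on the dense subspace $\Al^\infty\Omega$.

\step{2} Essential self-adjointness.

Let $A,B\in\Al^\infty$. We apply Lemma \ref{local} with $X=B_x$, for two radii $R\le R'$, and let $n\to\infty$. This bounds $\|(A_{R'}(t)-A_R(t))B_x\Omega\|$ by $CR^{-s}$. Since $\|A_R(t)\|=\|A\|$, the strong limit $\sigma_t(A)=\lim_RA_R(t)\in\MM$ exists, and for large $R$
\begin{equation}\label{rate}
 \|(\sigma_t(A)-A_R(t))B_x\Omega\|\le CR^{-s}\qquad(|t|\le R^{1-\eps},\ x\in\Z^d).
\end{equation}
Let $D(t)=(A_R(t)-\tau^n_t(A))\Omega_n$ and $I_R(t)=\int_0^tA_R(r)\,dr\in\Al^\infty$. Then
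\[
 A_R(t)\Omega_n-A\Omega_n-iL_nI_R(t)\Omega_n=D(t)-i\int_0^tL_nD(r)\,dr .
\]
For fixed $t$, Lemma \ref{local} bounds the right-hand side by $CR^{-s}$. We let $n\to\infty$, using \eqref{limit}, and then $R\to\infty$. We find that the bounded continuous function $\psi(t)=\sigma_t(A)\Omega$ satisfies
\begin{equation}\label{mild}
 \psi(t)=A\Omega+i\overline{L_0}\int_0^t\psi(r)\,dr\qquad(t\in\R).
\end{equation}
We now use a standard argument, cf.\ \cite{Che}. If $L_0^*u=\pm iu$, then \eqref{mild} gives $\sprod{u}{\psi(t)}=e^{\pm t}\sprod{u}{A\Omega}$. The left-hand side is bounded, so $\sprod{u}{A\Omega}=0$. As $A$ was arbitrary, $u=0$. This proves (i).

\step{3} The dynamics.

By (i) and \eqref{mild}, $\sigma_t(A)\Omega=e^{itL}A\Omega$. As a strong limit of bounded homomorphisms, $\sigma_t$ is multiplicative. Hence
\[
 \sigma_t(A)e^{itL}B\Omega=\sigma_t(AB)\Omega=e^{itL}AB\Omega,
\]
that is, $\tau_t(A)=\sigma_t(A)\in\MM$. Since $\Al^\infty$ is weakly dense in $\MM$ and $t$ is arbitrary, $\tau_t(\MM)=\MM$.

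To prove (iii), we replace the factors $\tau^n_{t_i}(A_i)$ by $(A_i)_R(t_i)$, one at a time and starting from the left. The product to the right of the factor being replaced is regular by Lemma \ref{regular}. By Lemma \ref{local}, the total error is therefore $O(R^{-s})$, uniformly in $n\ge10R$. Letting $n\to\infty$ and then $R\to\infty$ gives (iii).

If $\beta<\infty$, the KMS condition can be written in the form
\[
 \int f(t)\,\omega_n(A\tau^n_t(B))\,dt=\int f(t+i\beta)\,\omega_n(\tau^n_t(B)A)\,dt\qquad(\hat f\in C_0^\infty(\R)),
\]
see \cite[Proposition 5.3.12]{BR}. It passes to the limit by (iii) and dominated convergence, and it extends to $\MM$ by Kaplansky's density theorem. If $\beta=\infty$, then $\omega_n(A^*\delta_n(A))\ge0$, and $L\ge0$ follows from \eqref{limit}.

Finally, for $R=|x|_\infty/2$ and large $|x|$, the operator $A_R(t)$ commutes with $B_x$. So (iv) follows from \eqref{rate}, applied with $\eps/2$ in place of $\eps$, to $B_x$ and to $1$.
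\end{proof}

Consider a family of bounded operators $X$ in $\FF_{\T_n}$, indexed by $n$ and possibly by further parameters. We call it \emph{regular} if $\|X\|$ and each of the norms $\|L_n^kX\Omega_n\|$, $k\in\N$, are bounded over the family.

\begin{lemma}\label{regular}
Let $X$ be a regular family.
\begin{itemize}
\item[(i)] For all $k,m\ge0$, the norms $\|e^{itL_n}L_n^kX\Omega_n\|_m$ are bounded, uniformly in $t\in\R$.
\item[(ii)] The families $\tau^n_t(X)$, $t\in\R$, and $A_xX$, $x\in\Z^d$, are regular for every $A\in\Al^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $1=\sum_{r\ge0}\chi_r$ be a smooth dyadic partition of unity on $\R$. Write $\lambda^k\chi_r(\lambda)=\int g_r(u)e^{iu\lambda}\,du$ and put $X_r=\int g_r(u)\tau^n_{u+t}(X)\,du$. Then
\[
 X_r\Omega_n=e^{itL_n}L_n^k\chi_r(L_n)X\Omega_n,\qquad\|\ad_{H_n}^iX_r\|\le\|g_r^{(i)}\|_1\|X\|\le C2^{r(k+i)} .
\]
By (c), $\|X_r\Omega_n\|_{2m}\le C2^{r(k+m')}$. Since $X$ is regular, $\|X_r\Omega_n\|\le C_s2^{-rs}$ for every $s$. The claim follows by summing the inequality $\|X_r\Omega_n\|_m\le\|X_r\Omega_n\|^{1/2}\|X_r\Omega_n\|_{2m}^{1/2}$ over $r$.

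(ii) For $\tau^n_t(X)$ this is clear. For $A_xX$ it follows from (i), \eqref{deltak} and
\[
 L_n^kA_xX\Omega_n=\sum_{i=0}^k\binom ki\delta_n^i(A_x)L_n^{k-i}X\Omega_n .\qedhere
\]
\end{proof}

\begin{lemma}\label{local}
Let $A\in\Al^\infty$, let $X$ be a regular family, and let $s>0$. For large $R$, $n\ge10R$ and $|t|\le R^{1-\eps}$,
\[
 \|(\tau^n_t(A)-A_R(t))X\Omega_n\|+\|L_n(\tau^n_t(A)-A_R(t))\Omega_n\|\le CR^{-s}.
\]
\end{lemma}

\begin{proof}
We write $O(R^{-\infty})$ for quantities that are $O(R^{-s})$ for all $s$, uniformly in all parameters. Let $\psi=X\Omega_n$ and $\phi=X'\Omega_n$, where $X'$ is another regular family. We first show that
\begin{equation}\label{weak}
 \sprod{\phi}{(\tau^n_t(A)-A_R(t))\psi}=O(R^{-\infty}).
\end{equation}
Let $\psi_r=e^{-irL_n}\psi$ and $\phi_r=e^{-irL_n}\phi$. Differentiating $\sprod{\phi_r}{A_R(t-r)\psi_r}$, we see that the left-hand side of \eqref{weak} equals
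\[
 i\int_0^t\sprod{\phi_r}{[H_n-\tilde H,A_R(t-r)]\psi_r}\,dr .
\]
The terms $\Phi^n_Z$ with $Z\cap Q_R=\emptyset$ do not contribute. With $W_Z=\Phi^n_Z-\tilde\Phi_Z$, we may thus replace $H_n-\tilde H$ by
\begin{equation}\label{split}
 \sum_{Z\cap Q_R\ne\emptyset}W_Z\ +\sum_{Z\cap Q_R\neq\emptyset,\ Z\not\subset Q_R}\tilde\Phi_Z .
\end{equation}

Consider the first sum. If $\diam Z\le E$, then $Z\subset Q_{2R}\subset Q_{n/5}$ and
\[
 W_Z=(\Phi^n_Z-\Phi_Z)+(1-P_Z)\Phi_Z+P_Z\Phi_Z(1-P_Z).
\]
Since $K_Z>E$ on the range of $1-P_Z$, (b) and \eqref{tempered} give $\|W_Z\psi_r\|\le C_mE^{-m}\|\psi_r\|_{m'}$ for all $m$. The number of such sets is polynomial in $R$. If $\diam Z>E$, then $W_Z=\Phi^n_Z$, and we use the decay in \eqref{tempered}. By Lemma \ref{regular} and $E=R^\eta$ we conclude that $\sum_Z\|W_Z\psi_r\|=O(R^{-\infty})$, uniformly in $r$. The same holds for $\phi_r$. As $W_Z$ is symmetric,
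\[
 |\sprod{\phi_r}{[W_Z,A_R(t-r)]\psi_r}|\le\|A\|\big(\|W_Z\phi_r\|\|\psi\|+\|\phi\|\|W_Z\psi_r\|\big),
\]
so the first sum contributes $O(R^{-\infty})$.

The non-zero terms in the second sum of \eqref{split} are localized at a distance of at least $R/2$ from $A$. By Lemma \ref{LR} and \eqref{J}, each of them satisfies
\[
 \|[\tilde\Phi_Z,A_R(t-r)]\|\le CE^{c_0}\exp\big(CR^{c_0\eta+1-\eps}-\tfrac12R^{1-\eta}\big).
\]
This is $O(R^{-\infty})$ because $(c_0+1)\eta<\eps$. We have proved \eqref{weak}.

To pass from \eqref{weak} to a norm estimate, we use that both evolutions are multiplicative:
\begin{align*}
 \|(A_R(t)-\tau^n_t(A))\psi\|^2={}&\sprod{\psi}{\big((A^*A)_R(t)-\tau^n_t(A^*A)\big)\psi}\\
 &-2\Rea\sprod{\tau^n_t(A)\psi}{(A_R(t)-\tau^n_t(A))\psi}.
\end{align*}
The family $X'=\tau^n_t(A\tau^n_{-t}(X))=\tau^n_t(A)X$ is regular by Lemma \ref{regular}. So \eqref{weak} applies to both terms, and the first bound of the lemma follows.

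Now let $D=(A_R(t)-\tau^n_t(A))\Omega_n$. We have just seen that $\|D\|=O(R^{-\infty})$. By \eqref{deltak} and \eqref{U},
\[
 \|L_n^2D\|\le\|\delta_n^2(A_R(t))\Omega_n\|+\|\delta_n^2(A)\Omega_n\|
\]
is bounded by a fixed power of $R$. Hence $\|L_nD\|^2\le\|D\|\,\|L_n^2D\|=O(R^{-\infty})$.
\end{proof}

\section{Bose and Fermi gases}\label{sec:gas}

In this section $H_n$ is the Hamiltonian of the gas in $\Lambda_n$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, where $|x|$ is the periodic distance if $x\in\Lambda_n$. The potentials $v_n$ and their derivatives are $O(\langle x\rangle^{-s})$ for all $s$, uniformly in $n$. They also satisfy \eqref{superstable} on the torus, with constants independent of $n$. To see this, apply \eqref{superstable} to many periodic copies of a configuration and divide by the number of copies; the interaction of each point with its own images only changes $b_2$.

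\subsection{The gas as a lattice system}

By a theorem of Coifman and Meyer \cite{CM,AWW}, there is a real function $w\in C_0^\infty((-\frac12,\frac32))$ such that the functions
\[
 \sqrt2\,w(x-l)\cos\big(\pi(j-\tfrac12)(x-l)\big)\qquad(l\in\Z,\ j\in\N)
\]
form an orthonormal basis of $L^2(\R)$. The construction involves only neighboring intervals, and with $l\in\Z/n\Z$ it gives an orthonormal basis of $L^2(\R/n\Z)$. Let $e_\alpha$, $\alpha=(l_\alpha,j_\alpha)$, be the products of $d$ such functions, and let $p_\alpha$ be the vector with components $\pi(j_{\alpha,i}-\frac12)$. Then $|p_\alpha|\ge|j_\alpha|$, and $e_\alpha$ is supported in $O_{l_\alpha}$, where $O_l=l+(-\frac12,\frac32)^d$. We let $\hh_l$ be the closed span of the $e_\alpha$ with $l_\alpha=l$. For every bounded set $O$, $L^2(O)$ is contained in a finite sum of the spaces $\hh_l$. So the two definitions of $\Al$ agree.

Define
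\[
 r_{\alpha\gamma}=\sprod{e_\gamma}{(-\Delta-|p_\alpha|^2)e_\alpha},\qquad u_{\alpha\gamma}(x)=\int e_\alpha(y)e_\gamma(y)v_n(y-x)\,dy .
\]
Both vanish unless $|l_\alpha-l_\gamma|_\infty\le1$. The product $e_\alpha e_\gamma$ is a sum of smooth bump functions times plane waves whose frequencies have modulus at least $\pi|j_\alpha-j_\gamma|$. The same is true for $e_\gamma(-\Delta-|p_\alpha|^2)e_\alpha$, with coefficients $O(|j_\alpha|)$. Integration by parts gives, for all $s$ and all multi-indices $\nu$,
\begin{equation}\label{matrix}
 |r_{\alpha\gamma}|\le C|j_\alpha|\langle j_\alpha-j_\gamma\rangle^{-s},\qquad|\partial^\nu u_{\alpha\gamma}(x)|\le C\langle j_\alpha-j_\gamma\rangle^{-s}\langle x-l_\alpha\rangle^{-s}.
\end{equation}

\begin{prop}\label{ab}
The gas satisfies Hypotheses (a) and (b).
\end{prop}

\begin{proof}
Let $N$ be the total particle number. Superstability gives $H_n\ge d\Gamma(1-\Delta)-C_n$, so $e^{-tH_n}$ is of trace class. The operator $H_n$ commutes with $N$, and the potential energy and its derivatives are polynomially bounded in $N$. By elliptic regularity, $C^\infty(H_n)=C^\infty(d\Gamma(1-\Delta))$. This space equals $C^\infty(K_{\T_n})$, because a function on $\Lambda_n$ is smooth if and only if its coefficients in the basis $(e_\alpha)$ decrease rapidly. On this space,
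\[
 H_n=\sum_\alpha(|p_\alpha|^2-\mu)a^*_\alpha a_\alpha+\sum_{\alpha,\gamma}r_{\alpha\gamma}a_\alpha^*a_\gamma+\frac12\sum_{\alpha,\gamma,\alpha',\gamma'}\Big(\int u_{\alpha\gamma}e_{\alpha'}e_{\gamma'}\Big)a^*_\alpha a^*_{\alpha'}a_{\gamma'}a_\gamma .
\]
Let $\Phi^n_Z$ be the sum of all monomials whose set of labels $l$ is exactly $Z$. This operator is even and symmetric. By \eqref{matrix} and a further integration by parts, the coefficients of its quartic monomials are bounded by
\[
 C\langle j_\alpha-j_\gamma\rangle^{-s}\langle j_{\alpha'}-j_{\gamma'}\rangle^{-s}(1+\diam Z)^{-s}.
\]
The operator $a^*_\alpha$ raises $K_Z$ by $|j_\alpha|$, and $a_\gamma$ vanishes on the spectral subspace $K_Z<|j_\gamma|$. Hence, for $l_\alpha,l_\gamma\in Z$,
\begin{equation}\label{aK}
 \|K_Z^ma^*_\alpha\psi\|\le C|j_\alpha|^m\|K_Z^{m+1}\psi\|,\qquad\|K_Z^ma_\gamma\psi\|\le|j_\gamma|^{-s}\|K_Z^{m+s+1}\psi\|.
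\end{equation}
For large $s$ the sums over all indices $j$ converge absolutely, which proves \eqref{tempered}.

The operators $\Phi_Z$ are defined in the same way with $v$ in place of $v_n$. Thus $\delta(A)$ is the commutator of $A$ with \eqref{H}, expanded in the basis $(e_\alpha)$. On $|x|_\infty\le2n/5+2$, the function $v_n-v$ and its derivatives are $O(n^{-s})$ for all $s$. So the same estimates prove (b).
\end{proof}

\subsection{Local regularity}

\begin{prop}\label{c}
The gas satisfies Hypothesis (c), for every $\beta\in(0,\infty]$.
\end{prop}

We drop the index $n$ for the rest of this subsection. The proof uses the pull-through formula
\begin{equation}\label{pull}
 La(y)\phi=a(y)L\phi+\big(\Delta_y+\mu-U(y)\big)a(y)\phi,\qquad U(y)=\sum_iv(y-x_i),
\end{equation}
where the $x_i$ are the positions of the remaining particles. The following substitute for semi-boundedness is a form of the energy--entropy balance inequality \cite[Section 5.3.1]{BR}.

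\begin{lemma}\label{KMS}
Let $\beta_0=\min(\beta,1)$, let $\lambda>0$, and suppose that $B$ and $B^*$ map $C^\infty(H)$ continuously into itself. Then
\begin{align}
 \|1(L\le-\lambda)B\Omega\|^2&\le e^{-\beta_0\lambda}\|B^*\Omega\|^2,\label{KMS1}\\
 \sprod{B\Omega}{LB\Omega}&\ge-\lambda\|B\Omega\|^2-2\beta_0^{-1}e^{-\beta_0\lambda/2}\|B^*\Omega\|^2.\label{KMS2}
\end{align}
\end{lemma}

\begin{proof}
Use an eigenbasis of $H$, with eigenvalues $E_i$ and Gibbs weights $\rho_i$. The spectral measure of $L$ for the vector $B\Omega$ gives the weight $|B_{ij}|^2\rho_j$ to the point $E_i-E_j$, and $\|B^*\Omega\|^2=\sum|B_{ij}|^2\rho_i$. If $u=E_j-E_i>0$, then $\rho_j\le e^{-\beta_0u}\rho_i$; for $\beta=\infty$ we even have $\rho_j=0$. This gives \eqref{KMS1}. Together with $ue^{-\beta_0u/2}\le2/\beta_0$, it gives \eqref{KMS2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{c}]
Let $\psi=X\Omega$, so that $L\psi=[H,X]\Omega$. Fix a site $l_0$; no constant will depend on it. Let
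\begin{equation}\label{G}
 G(x)=\sum_{q\in\Z^d}\big(1+\kappa^2|x-l_0+nq|^2\big)^{-(d+1)/2},\qquad M=1+\sum_iG(x_i),
\end{equation}
where $\kappa\in(0,1]$ is given by Lemma \ref{weight} and the norm is the Euclidean one. Then
\[
 \langle x-l_0\rangle^{-d-1}\le G(x)\le C,\qquad|\nabla G|+|\Delta G|\le CG,\qquad\sum_lG(l)\le C.
\]

Let $\NN(O)$ be the number of particles in $O$. If $f$ is supported in $O$, then
\begin{equation}\label{aM}
 \|M^ka(f)\psi\|\le C\|f\|\,\|M^k\NN(O)^{1/2}\psi\|,\qquad\|M^ka^*(f)\psi\|\le C\|f\|\,\|M^k(\NN(O)+1)^{1/2}\psi\| .
\end{equation}
These bounds follow from the Cauchy--Schwarz inequality, since $a(y)M=(M+G(y))a(y)$ and $\int_O\|(\NN(O)+1)^{-1/2}a(y)\chi\|^2dy\le\|\chi\|^2$ for every vector $\chi$.

\step{1} For all integers $k\ge0$,
\begin{equation}\label{number}
 \|M^kX\Omega\|\le C_k[X]_k .
\end{equation}

Let $\phi=M^k\psi$. We estimate the real number
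\[
 I=\int G(y)\sprod{a(y)\phi}{La(y)\phi}\,dy
\]
from both sides. Put $T=\int G(y)\|\nabla a(y)\phi\|^2dy$ and $V_G=\sum_{i\ne j}G(x_i)v(x_i-x_j)$. By \eqref{pull} and an integration by parts,
\begin{equation}\label{upper}
 I\le\Rea\sprod{(M-1)\phi}{L\phi}-T-\sprod{\phi}{V_G\phi}+C\sprod{\phi}{M\phi}.
\end{equation}

For the lower bound, choose $\zeta\in C_0^\infty(O_0)$ real such that the translates $\zeta_l=\zeta(\cdot-l)$ satisfy $\sum_l\zeta_l^2=1$. Let $f_{l,p}(y)=2^{-d/2}\zeta_l(y)G(y)^{1/2}e^{ip\cdot y}$ for $p\in\pi\Z^d$. By Parseval's identity on the cubes $O_l$,
\[
 I=\sum_{l,p}\sprod{a(f_{l,p})\phi}{La(f_{l,p})\phi},\qquad\sum_{l,p}\big(1+\tfrac12|p|^2\big)\|a(f_{l,p})\phi\|^2\le T+C\sprod{\phi}{M\phi}.
\]
We apply \eqref{KMS2} to $B=a(f_{l,p})M^kX$ with $\lambda=1+\frac12|p|^2$. We have $\|B^*\Omega\|\le\|X\|\,\|M^ka^*(f_{l,p})\Omega\|$. By \eqref{aM} and $\sum_lG(l)(\NN(O_l)+1)\le CM$,
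\[
 \sum_l\|M^ka^*(f_{l,p})\Omega\|^2\le C\|M^{k+1/2}\Omega\|^2,
\]
uniformly in $p$. The sum over $p$ converges because of the factor $e^{-\beta_0\lambda/2}$, and we obtain
\begin{equation}\label{lower}
 I\ge-T-C\sprod{\phi}{M\phi}-C\|X\|^2\|M^{k+1/2}\Omega\|^2.
\end{equation}

Next we use the localization formula
\[
 \Rea\sprod{F_1\psi}{LF_2\psi}=\Rea\sprod{F_1F_2\psi}{L\psi}+\sprod{\psi}{(\nabla F_1\cdot\nabla F_2)\psi},
\]
which holds for real functions $F_1,F_2$ of the configuration. We take $F_1=(M-1)M^k$ and $F_2=M^k$. Since $|\nabla M|^2=\sum_i|\nabla G(x_i)|^2\le CM$, we get
\[
 \Rea\sprod{(M-1)\phi}{L\phi}\le\|M^{k+1}\psi\|\,\|M^kL\psi\|+C\|M^k\psi\|^2.
\]
By Lemma \ref{weight}, $V_G\ge cM^2-CM$ with $c>0$. When we compare \eqref{upper} and \eqref{lower}, the term $T$ cancels, and we are left with
\[
 c\|M^{k+1}\psi\|^2\le\|M^{k+1}\psi\|\,\|M^kL\psi\|+C\|M^{k+1/2}\psi\|^2+C\|X\|^2\|M^{k+1/2}\Omega\|^2.
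\]
Here $\|M^{k+1/2}\psi\|^2\le\|M^{k+1}\psi\|\,\|M^k\psi\|$. For $X=1$ we have $L\psi=0$ and obtain $\|M^{k+1}\Omega\|\le C\|M^k\Omega\|$. So all moments of $M$ in $\Omega$ are bounded. For general $X$ it follows that
\[
 \|M^{k+1}X\Omega\|\le C\big(\|M^k[H,X]\Omega\|+\|M^kX\Omega\|+\|X\|\big),
\]
and \eqref{number} follows by induction.

\step{2} For every integer $s\ge0$ there is an $s'$ such that, for all $\alpha$ and $X$,
\begin{equation}\label{momentum}
 \|a_\alpha X\Omega\|\le C_s|j_\alpha|^{-s}[X]_{s'} .
\end{equation}

We take $l_0=l_\alpha$. If $|l_\gamma-l_\alpha|_\infty\le1$, then \eqref{aM} and Step 1 give
\begin{equation}\label{Ma}
 \|M^ka_\gamma\psi\|\le C[X]_{k+1}.
\end{equation}
In particular, \eqref{momentum} holds for $s=0$. Assume that it holds for some $s$. Integrating \eqref{pull} against $e_\alpha$, we find
\[
 (L+|p_\alpha|^2)a_\alpha\psi=a_\alpha[H,X]\Omega+\mu a_\alpha\psi-\sum_\gamma r_{\alpha\gamma}a_\gamma\psi-\sum_\gamma\Big(\sum_iu_{\alpha\gamma}(x_i)\Big)a_\gamma\psi .
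\]
By \eqref{matrix}, $\sum_i|u_{\alpha\gamma}(x_i)|\le C_m\langle j_\alpha-j_\gamma\rangle^{-m}M$ for all $m$. By H\"older's inequality, \eqref{Ma} and the induction hypothesis,
\[
 \|Ma_\gamma\psi\|\le\|a_\gamma\psi\|^{s/(s+1)}\|M^{s+1}a_\gamma\psi\|^{1/(s+1)}\le C|j_\gamma|^{1-s}[X]_{s'} .
\]
We use the induction hypothesis and \eqref{matrix} for the other three terms as well. The sums over $\gamma$ are convolutions with rapidly decreasing sequences, so
\[
 \|(L+|p_\alpha|^2)a_\alpha\psi\|\le C|j_\alpha|^{1-s}[X]_{s'} .
\]
We now split $a_\alpha\psi$ according to whether $L>-\frac12|p_\alpha|^2$ or not. On the first spectral subspace, $L+|p_\alpha|^2\ge\frac12|p_\alpha|^2$. On the second we apply \eqref{KMS1} with $B=a_\alpha X$. This gives
\[
 \|a_\alpha\psi\|\le C|p_\alpha|^{-2}|j_\alpha|^{1-s}[X]_{s'}+e^{-\beta_0|p_\alpha|^2/4}\|X\|\,\|a_\alpha^*\Omega\| .
\]
Since $\|a^*_\alpha\Omega\|\le C$ and $|p_\alpha|\ge|j_\alpha|$, this is \eqref{momentum} for $s+1$.

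\step{3} Conclusion.

Let $n_{l,j}=a^*_{l,j}a_{l,j}$ and $N_l=\sum_jn_{l,j}$. Since $\hh_l\subset L^2(O_l)$, the operators $N_l$ and $\NN(O_l)$ commute and $N_l\le\NN(O_l)$. Step 1 with $l_0=l$ therefore gives $\|N_l^k\psi\|\le C[X]_k$. In the occupation number basis,
\[
 K_l^m\le N_l^m\sum_j|j|^m1(n_{l,j}\ge1).
\]
Since $\|1(n_{l,j}\ge1)\psi\|\le\|a_{l,j}\psi\|$, it follows that
\[
 \|K_l^m\psi\|\le\sum_j|j|^m\|N_l^{2m}\psi\|^{1/2}\|a_{l,j}\psi\|^{1/2}.
\]
By Step 2 this is at most $C[X]_{m'}$, uniformly in $l$ and $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{ab} and \ref{c}, Theorem \ref{abstract} applies. By Lemma \ref{dense}, $\Al_0\subset\Al^\infty$, which gives (iii) and (iv). By the same lemma and \eqref{deltak} with $k=1$, the space $\Al_0\Omega$ is dense in $\Al^\infty\Omega$ with respect to the graph norm of $L_0$. So $L_0$ has the same closure on both domains, and (i) and (ii) follow.
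\end{proof}

\appendix
\section{Appendix}

The first lemma is the bound of Lieb and Robinson \cite{LR}, with the constants that we need.

\begin{lemma}\label{LR}
Let $\tilde H=\sum_Z\Psi_Z$ be a finite sum of bounded, even, self-adjoint operators localized in sets with $|Z|\le4$ and $\diam Z\le E$. Let $J=\sup_l\sum_{Z\ni l}\|\Psi_Z\|$. Suppose $A$ is localized in $Y$, and $B$ is even and localized at distance $r>0$ from $Y$. Then $A(t)=e^{it\tilde H}Ae^{-it\tilde H}$ satisfies
\[
 \|[A(t),B]\|\le2\|A\|\|B\|\,|Y|\,e^{8eJ|t|-r/E}.
\]
\end{lemma}

\begin{proof}
We may assume $t\ge0$. Let $H_Y=\sum_{Z\cap Y\ne\emptyset}\Psi_Z$ and $f(t)=[A(t),B]$. By the Jacobi identity, $f'=i[H_Y(t),f]-i[A(t),[H_Y(t),B]]$. The first term preserves the norm, so
\[
 \|[A(t),B]\|\le\|[A,B]\|+2\|A\|\sum_{Z\cap Y\ne\emptyset}\int_0^t\|[\Psi_Z(u),B]\|\,du .
\]
We iterate this inequality. Only chains of $k\ge r/E$ successively overlapping sets reach $B$, and they contribute at most $2\|A\|\|B\||Y|(8Jt)^k/k!$. Finally, $\sum_{k\ge r/E}x^k/k!\le e^{ex-r/E}$ for $x\ge0$.
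\end{proof}

\begin{lemma}\label{weight}
There are $\kappa\in(0,1]$ and $c,C>0$, independent of $n$ and $l_0$, such that $G$ and $M$ from \eqref{G} satisfy
\[
 \sum_{i\ne j}G(x_i)v_n(x_i-x_j)\ge cM^2-CM .
\]
\end{lemma}

\begin{proof}
Let $l_i$ be the label of the unit cube containing $x_i$, and let $g_i=G(l_i)$. We apply superstability to the points with $g_i>u$ and integrate over $u>0$. This gives
\[
 \sum_{i\ne j}\min(g_i,g_j)\,v_n(x_i-x_j)\ge2\sum_lG(l)\big(b_1\NN_l^2-b_2\NN_l\big).
\]
With constants independent of $\kappa$, we have $|\nabla G|\le C\kappa G$ and $G(y)\le C\langle x-y\rangle^{d+1}G(x)$. Therefore
\[
 |G(x_i)-\min(g_i,g_j)|\le C\kappa\langle l_i-l_j\rangle^{d+2}\,G(l_i).
\]
By the rapid decay of $v_n$ and the Schur test, replacing $\min(g_i,g_j)$ by $G(x_i)$ changes the sum by at most $C\kappa\sum_lG(l)\NN_l^2$. We fix $\kappa$ so that $C\kappa\le b_1$. It remains to note that $\sum_lG(l)\NN_l\le CM$ and that
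\[
 (M-1)^2\le C\sum_lG(l)\cdot\sum_lG(l)\NN_l^2\le C\sum_lG(l)\NN_l^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{dense}
We have $\Al_0\subset\Al^\infty$. If $A\in\Al^\infty$ is localized in $Z$ and $m$ is given, then there are an $m'$ and operators $A_i\in\Al_0$, localized in $Z$, such that $\|K_Z^m(A-A_i)K_Z^{-m'}\|\to0$.
\end{lemma}

\begin{proof}
A function $f\in C_0^\infty(\R^d)$ lies in a finite sum of the spaces $\hh_l$, and its coefficients decrease rapidly. By \eqref{aK}, $a(f)$ is tempered. For bosons, $W(f)^*K_ZW(f)=K_Z+a(g)+a^*(g)+\mathrm{const}$, where $g$ again has rapidly decreasing coefficients. So $W(f)$ is tempered as well.

Write $K=K_Z$ and $P=1(K\le E)$. Since $A$ is tempered, $\|K^m(A-PAP)K^{-m'}\|\le C/E$ for a suitable $m'>m$. Next, let $E'\ge E$ and let $\Pi$ be the projection onto the states with no particle in the modes $|j|>E'$ of $Z$. Then $PAP=A'\Pi$, where $A'$ acts only on the finitely many modes $|j|\le E'$ and is a finite matrix in their occupation number basis. We have $\|K^mA'K^{-m}\|\le C_E$ uniformly in $E'$, and $K>E'$ on the range of $1-\Pi$. Hence $\|K^m(A'-PAP)K^{-m'}\|\le C_E/E'$.

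For fermions, $A'\in\Al_0$. For bosons, $A'=\int\varphi(z)W(\sum_\alpha z_\alpha e_\alpha)\,dz$ with a Schwartz function $\varphi$ of finitely many complex variables. The map $z\mapsto K^mW(\sum_\alpha z_\alpha e_\alpha)K^{-m'}$ is norm continuous and polynomially bounded. So Riemann sums of the integral give the required approximation.
\end{proof}

\end{document}
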